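\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{a4}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\qed{\hfill\mbox{$\Box$}\medskip}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}

\title{Pointwise failure of averaging in slow-fast systems with hyperbolic fast motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the slow motion in a fully coupled slow-fast system whose fast flow
is Anosov. As the small parameter tends to zero, the slow motion converges in
measure to the averaged one. Kifer asked whether it also converges almost
everywhere. We show that typically it does not.

If the unstable bundle is one-dimensional, then for an open and dense set of
smooth systems there is no convergence at any initial condition, and every
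path permitted by the invariant measures of the fast flow is a limit point.
In any dimension, a $C^r$ generic system, $2\le r<\infty$, diverges almost
everywhere. We also prove almost everywhere divergence of the ergodic
adiabatic invariant for a particle on a slowly deformed analytic surface of
negative curvature.
\end{abstract}

\section{Introduction}

Let a fast variable $y$, which belongs to a closed manifold $M$, be coupled
to a slow variable $z\in\R^d$ by the equations
\begin{equation}\label{Eq:full}
\dot y=b(y,z),\qquad \dot z=\eps B(y,z),\qquad y(0)=y_0,\quad z(0)=z_0 .
\end{equation}
At $\eps=0$ the variable $z$ becomes a parameter, and the first equation
defines the {\em frozen flow\/} $\varphi^t_z$ on $M$. The averaging principle
predicts that the slow motion
\[
Z_\eps(\tau)=z(\tau/\eps),\qquad 0\le\tau\le T,
\]
converges as $\eps\to0$ to the solution of $Z'=\bar B(Z)$, where $\bar B(z)$
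is the mean of $B(\cdot,z)$ over the natural invariant measure of $\varphi_z$.

If $b$ does not depend on $z$ and this measure is ergodic, the ergodic
theorem gives convergence for almost every $y_0$. In the fully coupled case
the general results are weaker. Anosov \cite{Anosov} and Kasuga \cite{Kasuga}
proved convergence in measure for ergodic frozen flows with a smooth
invariant measure. For hyperbolic frozen flows Kifer \cite{Kifer04,Kifer09}
showed that the initial conditions which produce a given deviation have
measure at most $e^{-c/\eps}$. Since $\eps$ is a continuous parameter, even
this estimate does not determine the behaviour at a fixed initial condition.
The question whether convergence holds almost everywhere in the hyperbolic
case is raised in \cite{Kifer09}, after Theorem~1.2.3.

Several examples of nonconvergence are known. Neishtadt's example (see
\cite{KiferSurvey}) has a rotation as the fast motion and is based on capture
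into a resonance. Bakhtin and Kifer \cite{BK} constructed discrete time
examples with expanding maps. Korepanov, Kosloff and Melbourne
\cite[Proposition~7.1]{KKM} obtained divergence at every point for the fast
map $y\mapsto 2y+\eps^\beta$ on the circle, by solving explicitly for a
suitable $\eps$. It is predicted in \cite{Kifer09} that examples also exist
among hyperbolic flows.

In this paper we prove that for Anosov flows nonconvergence is the typical
behaviour. When the unstable bundle is one-dimensional we find all limit
points of $Z_\eps$. This case includes Hamiltonian systems with two fast
degrees of freedom. To our knowledge, these are the first nonconvergence
results for open or generic classes of systems with hyperbolic fast motion.

We prescribe the slow drift by switching between periodic orbits of the
frozen flow. This device is due to Gelfreich and Turaev \cite{GT} and to
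Br\"annstr\"om and Gelfreich \cite{BG}, who select an initial condition for a
given $\eps$. Here the initial condition is given and, as in the examples
above, only $\eps$ can be selected. The main task is to show that the
coupling makes this freedom sufficient. Invariant cones, expanding discs and
their distortion are standard tools of averaging theory, see
\cite{Dolgopyat,Kifer09}.

The results are stated in Section~\ref{Se:results}.
Section~\ref{Se:periodic} deals with averages over frozen periodic orbits.
In Section~\ref{Se:discs} we show how to steer an unstable disc, and in
Section~\ref{Se:eps} we produce such a disc from an interval of values of
$\eps$. Sections~\ref{Se:proof1}--\ref{Se:proof3} contain the proofs of the
three theorems.

\section{Admissible paths and limit points of the slow motion\label{Se:results}}

Let $M$ be a closed connected Riemannian manifold of dimension $m$, let
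$D\subset\R^d$ be an open ball, and put $P=M\times\overline D$. We use the
following assumptions.
\begin{itemize}
\item[{[A1]}] For every $z\in\overline D$ the flow $\varphi_z$ is a transitive
Anosov flow.
\item[{[A2]}] Its unstable bundle $E^u$ is one-dimensional.
\end{itemize}
Let ${\cal S}^r$ be the set of $C^r$ pairs $(b,B)$ on $P$ which satisfy [A1].
It is open in the $C^r$ topology. Given $z_0\in D$, we always assume that
$0<T\max|B|<\dist(z_0,\partial D)$, so the slow motion stays in $D$. Limits of
$Z_\eps$ are understood in the uniform norm on $[0,T]$.

\begin{Definition}
Let $R(z)\subset\R^d$ be the compact convex set of the vectors
$\int B(y,z)\,d\mu(y)$, where $\mu$ runs over the invariant probability
measures of $\varphi_z$. A Lipschitz path $\Gamma:[0,T]\to D$ is
{\em admissible\/} if $\Gamma(0)=z_0$ and $\Gamma'(\tau)\in R(\Gamma(\tau))$
for almost all $\tau$.
\end{Definition}

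\begin{Theorem}\label{Thm:1}
Among the systems in ${\cal S}^\infty$ which satisfy {\rm[A2]} there is an open
and dense set with the following property. For every $(y_0,z_0)\in M\times D$
and every $T$, the limit points of $Z_\eps$ as $\eps\to0$ are exactly the
admissible paths. There is more than one such path, so $Z_\eps$ has no limit.

Moreover, given an admissible path $\Gamma$ and $\eta>0$, every interval
$[\eps,\eps+\eps^2]$ with sufficiently small $\eps>0$ contains a value $\eps'$
such that $\|Z_{\eps'}-\Gamma\|<\eta$.
\end{Theorem}

Some systems must be excluded, as the case of $b$ independent of $z$ shows.
The next theorem has no restriction on the dimension of $E^u$.

\begin{Theorem}\label{Thm:2}
Let $2\le r<\infty$. For every system in a residual subset of ${\cal S}^r$ and
Lebesgue almost every $(y_0,z_0)\in M\times D$, the slow motion $Z_\eps$ has
no limit as $\eps\to0$, however small $T$ is.
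\end{Theorem}

Our last result is Hamiltonian and has explicit hypotheses. Let $g_\tau$,
$0\le\tau\le T$, be a smooth family of metrics of negative curvature on a
closed connected oriented surface. Here $T>0$ is arbitrary. Consider the
particle with Lagrangian $\frac12g_{\eps t}(\dot q,\dot q)$ and unit initial
speed, and let $E(t)$ be its energy. The ergodic adiabatic invariant of this
system is the product of the energy and the area of the surface. Thus
\[
I_\eps=\log\frac{E(T/\eps)}{E(0)}
\]
converges in measure to $\log(\mathrm{Area}\,g_0/\mathrm{Area}\,g_T)$. Let
$R_-(\tau)$ and $R_+(\tau)$ be the infimum and the supremum of
$-2\,\partial_\tau\log\mathrm{length}_{g_\tau}(\gamma)$ over the closed
geodesics $\gamma$.

\begin{Theorem}\label{Thm:3}
Suppose that $g_0$ and $h=\partial_\tau g_\tau|_{\tau=0}$ are real analytic,
and that $h$ is not the sum of a Lie derivative of $g_0$ and a constant
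multiple of $g_0$. Then for almost every initial unit vector the limit points
of $I_\eps$ as $\eps\to0$ form the interval
\[
\Bigl[\int_0^TR_-(\tau)\,d\tau,\ \int_0^TR_+(\tau)\,d\tau\Bigr],
\]
and this interval has positive length.
\end{Theorem}

In Sections~\ref{Se:periodic}--\ref{Se:eps} the system is of class $C^\infty$
and satisfies [A1]. There we also allow $b$ to depend smoothly on $\eps$, in
which case the frozen flow is taken at $\eps=0$. The letters $C$ and $c$
denote positive constants independent of $\eps$.

\section{Averages over periodic orbits of the frozen system\label{Se:periodic}}

We recall some standard facts (see \cite{FH}). The splitting
$TM=E^s\oplus\R b\oplus E^u$ is H\"older continuous on $P$ with some exponent
$\beta\in(0,1]$. We write $E^{cs}=E^s\oplus\R b$ and denote by $\Pi^{cs}$ and
$\Pi^u$ the projections defined by the splitting. There is $\lambda>0$ such
that, uniformly on $P$ and for $t\ge0$,
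\begin{equation}\label{Eq:hyp}
\|D\varphi^{-t}|_{E^u}\|+\|D\varphi^t|_{E^s}\|\le Ce^{-\lambda t},
\qquad \|D\varphi^t|_{E^{cs}}\|\le C .
\end{equation}
By structural stability every periodic orbit continues to a smooth family
$\gamma(z)$, $z\in\overline D$, and distinct orbits remain distinct. Let
$v_\gamma(z)$ be the time average of $B$ over $\gamma(z)$. By Sigmund's theorem
\cite{Sigmund}, the measures carried by single periodic orbits of a transitive
Anosov flow are weakly dense among its invariant probability measures. Hence
$R(z)$ is the closure of the set of all $v_\gamma(z)$.

\begin{Lemma}\label{Le:R}
The set $R(z)$ is a Lipschitz function of $z$ in the Hausdorff metric. Every
limit point of $Z_\eps$ is an admissible path.
\end{Lemma}

\noindent{\em Proof.}
Vary $z$ in a unit direction $n$. We parametrise $\gamma(z)$ by a fixed circle
in such a way that its variation $\xi(t)$ has no component along $b$. If
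$\alpha(t)$ is the variation of the time change, then
\[
{\cal L}\xi=\alpha b+\partial_zb\cdot n ,
\]
where ${\cal L}\xi=0$ is the variational equation of the frozen flow. So
$-\alpha$ is the $b$-component of $\partial_zb\cdot n$, and $\xi$ is the unique
periodic solution in $E^s\oplus E^u$. By (\ref{Eq:hyp}) both are bounded
independently of $\gamma$. Consequently the functions $v_\gamma$ have a common
Lipschitz constant, and the first statement follows.

For each $\eta>0$ there is $L$ such that the average of $B$ over any segment
of a $\varphi_z$-orbit of duration $L$ is $\eta$-close to $R(z)$, for all $z$.
Indeed, otherwise a limit of empirical measures of longer and longer segments
would be an invariant measure whose average is outside the corresponding set
$R(z)$. For small $\eps$ the same holds for the full system with $2\eta$ in
place of $\eta$. By convexity, if $\Gamma$ is a limit point of $Z_\eps$, then
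$(\Gamma(\tau+s)-\Gamma(\tau))/s$ is $Cs$-close to $R(\Gamma(\tau))$. It
remains to let $s\to0$.
\qed

\section{Unstable discs\label{Se:discs}}

We add the equation $\dot\eps=0$ to (\ref{Eq:full}) and denote the resulting
flow by $\Phi^t$. A tangent vector at $(y,z,\eps)$ is written as $V=(V^u,V')$,
where $V^u\in E^u$ and $V'=(V^{cs},\delta z,\delta\eps)$. For a small $a>0$
consider the cone
\begin{equation}\label{Eq:cone}
|V'|\le a|V^u|,\qquad |\delta z|+|\delta\eps|\le\eps^{1/4}|V^u| .
\end{equation}
Let $\nu=\dim E^u$. A $\nu$-plane in this cone is a graph $V'=GV^u$. The
distance between two such planes is the norm of the difference of their
operators $G$.

\begin{Lemma}\label{Le:cone}
If $a$ is small, there is $L_0$ such that for all small $\eps$ the
differential of $\Phi^{L_0}$ has the following properties. It maps the cone
{\rm(\ref{Eq:cone})} into the cone with both right hand sides halved, it
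expands the vectors of the cone at least four times, and it at least halves
the distances between $\nu$-planes in the cone.
\end{Lemma}

\noindent{\em Proof.}
At $\eps=0$ the component $\delta\eps$ is constant,
$\delta z(t)=\delta z+\delta\eps\int_0^tB\,ds$, and
\[
\delta y(t)=D\varphi^t\delta y+\int_0^tD\varphi^{t-s}
\bigl(\partial_zb\,\delta z(s)+\partial_\eps b\,\delta\eps\bigr)\,ds .
\]
Therefore (\ref{Eq:hyp}) gives
\[
V^u(t)=D\varphi^t(V^u+K_tV'),\qquad V'(t)=N_tV',
\]
with $\|K_t\|\le C$ and $\|N_t\|\le C(1+t)^2$. If $Ca\le1/2$, the vectors of
the cone are expanded at least $ce^{\lambda t}$ times. The planes are
transformed by the map
\[
G\mapsto N_tG(I+K_tG)^{-1}D\varphi^{-t}|_{E^u},
\]
which fixes $0$ and has Lipschitz constant $O(t^2e^{-\lambda t})$. We take
$t=L_0$ large. For this fixed time the estimates persist for small $\eps$.
Finally, the slow equation implies
\[
|\delta z(L_0)|\le|\delta z|+CL_0|\delta\eps|+O(\eps)|V| ,
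\]
which gives the statement about the second inequality in (\ref{Eq:cone}).
\qed

We fix a small $a$ and a small $\ell>0$. An {\em unstable disc\/} is a compact
ball of radius $\ell$, in the intrinsic metric, of an immersed
$\nu$-dimensional manifold tangent to the cones (\ref{Eq:cone}). The variable
$z$ changes by $O(\eps^{1/4})$ along an unstable disc. We only consider discs
over a fixed compact subset of $D$.

\begin{Lemma}\label{Le:steer}
For every $\eta>0$ there is $L$ such that the following holds for all small
$\eps$. If $W$ is an unstable disc with centre $(y,z,\eps)$ and $v\in R(z)$,
then there is $W'\subset W$ such that $\Phi^LW'$ is an unstable disc and
\[
\Bigl|\frac1L\int_0^LB\,dt-v\Bigr|<\eta
\]
along every trajectory which starts in $W'$.
\end{Lemma}

\noindent{\em Proof.}
The projection of $W$ to $M$ is uniformly transversal to the weak stable
foliation of $\varphi_z$ and has the complementary dimension. Hence there is
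$\delta>0$, independent of $W$, with the following property. If a periodic
orbit $\gamma(z)$ is $\delta$-dense in $M$, then $W$ contains a point $w$, at
distance at most $\ell/2$ from the centre, whose projection belongs to the
local stable manifold of $\gamma(z)$.

Take a measure with average $v$ and mix it with a small multiple of an
invariant measure of full support. Sigmund's theorem then provides a
$\delta/2$-dense periodic orbit with $|v_\gamma(z)-v|<\eta/2$. Its continuation
is $\delta$-dense and satisfies the same inequality for all nearby pairs
$(z,v)$. The graph of $R$ is compact, so finitely many families $\gamma$ serve
all pairs.

Let $L$ be a large multiple of $L_0$. Along the frozen orbit of the projection
of $w$, the average of $B$ over $[0,L]$ is $v_\gamma(z)+O(1/L)$. For fixed $L$
the average along the trajectory of $w$ in the full system differs from it by
$o(1)$ as $\eps\to0$. By Lemma~\ref{Le:cone} the set $\Phi^LW$ contains an
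unstable disc centred at $\Phi^Lw$. Let $W'$ be its preimage. The diameter of
$\Phi^tW'$ is at most $C\,4^{-(L-t)/L_0}$, so the averages along trajectories
from $W'$ differ by $O(1/L)$. We choose first $L$ large and then $\eps$ small.
\qed

Both proofs compare the full and the frozen systems on a fixed time interval
only. Therefore, for discs on which $\eps$ is constant, both lemmas remain true
if $b$ in (\ref{Eq:full}) is replaced by a field whose $C^1$ distance from $b$
tends to zero with $\eps$. The cones and the sets $R(z)$ are not changed.

\section{Dependence of the trajectory on the small parameter\label{Se:eps}}

In this section we assume [A2]. Fix $p=(y_0,z_0)$, write
$\varphi=\varphi_{z_0}$, and introduce coordinates $x=(\xi,\zeta)$ near the
frozen orbit by
\[
y=\exp_{\varphi^ty_0}\xi,\qquad z=z_0+\zeta .
\]
In a parallel frame along the orbit the system takes the form
\begin{equation}\label{Eq:x}
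\dot x=A(t)x+N(t,x,\eps),\qquad N(t,0,0)=0,\quad\partial_xN(t,0,0)=0 .
\end{equation}
All derivatives of $N$ with respect to $(x,\eps)$ are bounded uniformly in $t$.
A formal series $\sum_{j\ge1}\eps^jx_j(t)$, $x_j=(\xi_j,\zeta_j)$, satisfies
(\ref{Eq:x}) if
\[
\dot\zeta_j=g_j,\qquad {\cal L}\xi_j=f_j .
\]
Here $g_j$ is a polynomial in $x_1,\dots,x_{j-1}$, and $f_j$ is a polynomial in
these variables and $\zeta_j$. The coefficients of the polynomials are smooth
tensor fields evaluated at $(\varphi^ty_0,z_0)$. We define a particular formal
solution recursively by
\begin{equation}\label{Eq:tempered}
\begin{aligned}
\bar\zeta_j(t)&=\int_0^tg_j(s)\,ds,\\
\bar\xi_j(t)&=\int_0^tD\varphi^{t-s}\Pi^{cs}f_j(s)\,ds
-\int_t^\infty D\varphi^{t-s}\Pi^uf_j(s)\,ds .
\end{aligned}
\end{equation}
By (\ref{Eq:hyp}) and induction, the integrals converge and every $\bar x_j$
grows at most polynomially. Put
\begin{equation}\label{Eq:e}
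e_j(p)=-\bar\xi_j(0)=\int_0^\infty D\varphi^{-t}\Pi^uf_j(t)\,dt\in E^u(p).
\end{equation}

\begin{Definition}
The point $p$ is {\em sensitive\/} if $e_j(p)\ne0$ for some $j$.
\end{Definition}

If $k$ is the first such index, the Taylor coefficients of the true solution,
which has $x(0)=0$, are $\bar x_j$ for $j<k$ and $\bar x_k+(D\varphi^te_k,0)$
for $j=k$. Thus $e_1=\dots=e_j=0$ if and only if the first $j$ Taylor
coefficients of the true solution grow at most polynomially. This property is
preserved by smooth changes of the fast variable which depend on $z$.

\begin{Lemma}\label{Le:grow}
Let $p$ be sensitive. For every small $\eps$ there is $t_0=O(|\log\eps|)$ such
that $\Phi^{t_0}(\{p\}\times[\eps,\eps+\eps^2])$ contains an unstable disc.
\end{Lemma}

\noindent{\em Proof.}
Let $k$ be the first index with $e_k\ne0$, and let
$U(t)=\|D\varphi^t|_{E^u(p)}\|$. Since $E^u$ is one-dimensional,
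(\ref{Eq:hyp}) implies that the propagator of $\dot x=Ax$ from time $s$ to time
$t\ge s$ has norm at most $CU(t)/U(s)$. Let $t_1=O(|\log\eps|)$ be the first
time at which $\eps^kU(t_1)=\eps^{1/2}$.

The following estimates are uniform for $0\le t\le t_1$ and for values of the
parameter in $[\eps,\eps+\eps^2]$. We write $\omega$ for any quantity of the
form $\eps^{1/2}|\log\eps|^C$. The sum $\bar x=\sum_{j\le k}\eps^j\bar x_j$
satisfies (\ref{Eq:x}) with an error $O(\eps^{k+1}|\log\eps|^C)$, and the
$\eps$-derivative of this error is $O(\eps^k|\log\eps|^C)$. Put
$\Delta=x-\bar x$, so that $\Delta(0)=\eps^ke_k$. As long as
$|\Delta|\le2|e_k|\eps^kU(t)$, we have $|x|+|\bar x|=O(\eps^{1/2})$ and
\[
\dot\Delta=A\Delta+O(\omega|\Delta|)+O(\omega\eps^k).
\]
Variation of constants gives
\[
\Delta(t)=\eps^k\bigl(D\varphi^te_k+O(\omega U(t))\bigr).
\]
In particular the assumed bound on $\Delta$ holds up to $t_1$.

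The derivative $\Delta_1=\partial_\eps\Delta$ satisfies
$\Delta_1(0)=k\eps^{k-1}e_k$ and
\[
\dot\Delta_1=A\Delta_1+O(\omega|\Delta_1|)
+O\bigl(|\log\eps|^C(|\Delta|+\eps^k)\bigr).
\]
The last term is $O(\omega\eps^{k-1}U(t))$, and the same argument yields
\[
\Delta_1(t)=k\eps^{k-1}\bigl(D\varphi^te_k+O(\omega U(t))\bigr).
\]
Since $\partial_\eps\bar x=O(|\log\eps|^C)$, the vector $\partial_\eps x(t_1)$
has length of order $\eps^{-1/2}$ and makes an angle $o(1)$ with $E^u$. The
slow equation gives
\[
|\partial_\eps\zeta(t_1)|\le Ct_1\bigl(1+\eps\max_{t\le t_1}|\partial_\eps x|\bigr)
=O(|\log\eps|).
\]
So the image of our interval at time $t_1$ is tangent to the cones
(\ref{Eq:cone}) and has length at least $c\eps^{3/2}$. By Lemma~\ref{Le:cone}
its length exceeds $2\ell$ after a further time $O(|\log\eps|)$.
\qed

\begin{Lemma}\label{Le:follow}
Let $p$ be sensitive, let $\Gamma$ be admissible and let $\eta>0$. For every
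small $\eps$ there is $\eps'\in[\eps,\eps+\eps^2]$ with
$\|Z_{\eps'}-\Gamma\|<\eta$. Consequently the limit points of $Z_\eps$ are
exactly the admissible paths.
\end{Lemma}

\noindent{\em Proof.}
Take $L$ from Lemma~\ref{Le:steer} for an accuracy $\eta'$. Take $t_0$ and an
unstable disc $W_0$ from Lemma~\ref{Le:grow}, and put $t_n=t_0+nL$. Let $w_n$
be the mean velocity of $\Gamma$ on $[\eps t_n,\eps t_{n+1}]$. Suppose that
$W_n$ is constructed and its centre has slow component $z_n$. Let $v_n$ be the
point of $R(z_n)$ nearest to $w_n$. Lemma~\ref{Le:steer} with $v=v_n$ gives an
unstable disc $W_{n+1}\subset\Phi^LW_n$. We continue while $\eps t_{n+1}\le T$.

A point of the last disc defines a trajectory which starts at $p$ and has a
parameter $\eps'\in[\eps,\eps+\eps^2]$. Put $d_n=|z(t_n)-\Gamma(\eps t_n)|$.
We have $|z(t_n)-z_n|=O(\eps^{1/4})$. The sets $R(z)$ are convex and Lipschitz
in $z$, so $|v_n-w_n|\le Cd_n+o(1)$. Therefore
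\[
d_{n+1}\le d_n+\eps L\bigl(Cd_n+\eta'+o(1)\bigr),\qquad d_0=o(1),
\]
and $d_n\le Te^{CT}\eta'+o(1)$, where $C$ does not depend on $\eta'$. Since
$\eps t_0\to0$, $\eps L\to0$ and $\eps'/\eps\to1$, the same bound holds for
$\|Z_{\eps'}-\Gamma\|$. We choose $\eta'$ small. The last statement follows
from Lemma~\ref{Le:R}.
\qed

\section{Proof of Theorem~\ref{Thm:1}\label{Se:proof1}}

Consider three conditions on the system.
\begin{itemize}
\item[{[G1]}] The function $B$ and its first $m+d$ derivatives along $b$ have
no common zero in $P$.
\item[{[G2]}] There are three families of periodic orbits whose averages
$v_0(z)$, $v_1(z)$, $v_2(z)$ are not all equal at any $z\in\overline D$.
\item[{[G3]}] For some $k$ the sections $e_1,\dots,e_k$ have no common zero
in $P$.
\end{itemize}
Under [G3] every point is sensitive. Under [G2] the equations $Z'=v_i(Z)$ give
at least two different admissible paths from each $z_0$. In view of
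Lemma~\ref{Le:follow} it is enough to show that the three conditions are open
and dense.

Conditions [G1] and [G2] are clearly open. Since $b$ has no zeros, [G1] is
dense by the jet transversality theorem. To obtain [G2], take any three
periodic families and add $c_1\psi_1+c_2\psi_2$ to $B$. Here $c_i\in\R^d$, and
$\psi_i$ equals $1$ on the $i$-th family and $0$ on the other two. The new
averages all coincide at $z$ only if $(c_1,c_2)=(v_0-v_1,v_0-v_2)(z)$, and such
pairs form a null set in $\R^{2d}$. These two arguments do not use [A2].

The integrals (\ref{Eq:tempered}) converge uniformly in a neighbourhood of a
given system. Hence $e_j$ is continuous in the point and in the system, and
[G3] is open. It remains to approximate a system which satisfies [G1] by
systems which satisfy [G3].

\medskip\noindent{\em A family of perturbations.}
Let $w_i(y,z)$ be finitely many smooth vector fields on $M$ which depend on
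$z$. Let $H_{\sigma,z}$ be the time-one map of $\sum_i\sigma_iw_i(\cdot,z)$,
and consider the system
\begin{equation}\label{Eq:sigma}
\dot y=b-\eps(\partial_yH)^{-1}\partial_zH\cdot B,\qquad\dot z=\eps B .
\end{equation}
The substitution $Y=H_{\sigma,z}(y)$ transforms it into a system of the form
(\ref{Eq:full}) with the fields $H_*b$ and $B\circ H^{-1}$. These fields do not
depend on $\eps$ and tend to $b$ and $B$ as $\sigma\to0$. The substitution
preserves [G3]. So it suffices to verify [G3] for (\ref{Eq:sigma}) with some
arbitrarily small $\sigma$. The advantage of (\ref{Eq:sigma}) is that its
frozen flow does not depend on $\sigma$.

\medskip\noindent{\em Regularity.}
We claim that $e_j(p,\sigma)$ is smooth in $\sigma$, and that $e_j$ and its
$\sigma$-derivatives are H\"older in $p$ with an exponent $\alpha>0$
independent of $j$ and of the fields $w_i$. To compare vectors at different
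points we embed $M$ in a Euclidean space.

The two kernels in (\ref{Eq:tempered}) are bounded by $C$ and by
$Ce^{-\lambda(s-t)}$ respectively. For some $\Lambda$, their values for two
points $p,p'$ differ by at most $Ce^{\Lambda\max(s,t)}\dist(p,p')^\beta$. Choose
$\vartheta\in(0,1)$ with $(1-\vartheta)\lambda>\vartheta\Lambda$ and put
$\alpha=\vartheta\beta$. Interpolating between the two estimates, we bound the
differences of the kernels by
\[
Ce^{\vartheta\Lambda t}\dist(p,p')^\alpha\quad\mbox{and}\quad
Ce^{-(1-\vartheta)\lambda(s-t)}e^{\vartheta\Lambda s}\dist(p,p')^\alpha .
\]
Consider the functions $f(t,p)$ which satisfy, with $C$ depending on $f$,
\[
|f|\le C(1+t)^C,\qquad
|f(t,p)-f(t,p')|\le C(1+t)^Ce^{\vartheta\Lambda t}\dist(p,p')^\alpha .
\]
They form an algebra, which contains the smooth functions of
$(\varphi^ty_0,z_0)$. By the last bounds it is preserved by the integral
operators (\ref{Eq:tempered}), and these operators do not depend on $\sigma$.
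By induction all $\bar x_j$ and their $\sigma$-derivatives belong to the
algebra, with constants locally uniform in $\sigma$. Setting $t=0$ proves the
claim.

\medskip\noindent{\em Transversality.}
Fix $k$ with $\alpha k>m+d$, and fix $p=(y_0,z_0)\in P$. By [G1] there is
$n\in\R^d$ such that
\[
s(t)=\int_0^t\langle n,B(\varphi^{t'}y_0,z_0)\rangle\,dt'
=\langle n,\bar\zeta_1(t)\rangle
\]
is not constant for $t\ge0$. Take the fields
\[
w_j(y,z)=\langle n,z-z_0\rangle^j\,u_j(y),\qquad j=1,\dots,k .
\]
Along the formal solution, the derivative of the first right hand side of
(\ref{Eq:sigma}) with respect to $\sigma_j$ at $\sigma=0$ is
$-\eps^j(s^j)'u_j+O(\eps^{j+1})$. Therefore $\partial e_i/\partial\sigma_j=0$
for $i<j$, and (\ref{Eq:e}) gives
\begin{equation}\label{Eq:diag}
\frac{\partial e_j}{\partial\sigma_j}(p,0)=
-\int_0^\infty(s^j)'(t)\,D\varphi^{-t}\Pi^uu_j(\varphi^ty_0)\,dt .
\end{equation}

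If $y_0$ is not periodic, the map $t\mapsto\varphi^ty_0$ is injective. Then
(\ref{Eq:diag}) is the integral of $u_j$ against a non-zero finite
covector-valued measure on $M$. If $y_0$ has minimal period $T_0$ and unstable
multiplier $\mu$, then (\ref{Eq:diag}) equals
\[
-j\int_0^{T_0}s'(t)\,Q(s(t))\,D\varphi^{-t}\Pi^uu_j(\varphi^ty_0)\,dt,
\qquad Q(s)=\sum_{i\ge0}\mu^{-i}\bigl(s+i\,s(T_0)\bigr)^{j-1}.
\]
The polynomial $Q$ has leading coefficient $(1-\mu^{-1})^{-1}$, and $s$ is not
constant. So the measure is again non-zero. In both cases we can choose a
smooth $u_j$ for which (\ref{Eq:diag}) does not vanish. Then the map
$\sigma\mapsto e(p,\sigma)=(e_1,\dots,e_k)$ has rank $k$ at $\sigma=0$.

The rank remains equal to $k$ near $p$. We cover $P$ by finitely many such
neighbourhoods and include all the corresponding fields in (\ref{Eq:sigma}).
Then $e(p,\cdot)$ is a submersion on a small closed ball of parameters,
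uniformly in $p\in P$.

We finish with a counting argument familiar from embedding theory \cite{SYC}.
Take a $\delta$-net in $P$ with $O(\delta^{-m-d})$ points. If $e(\cdot,\sigma)$
has a zero, then $|e(p,\sigma)|\le C\delta^\alpha$ at some point $p$ of the net.
For a given $p$ this inequality defines a set of parameters of measure
$O(\delta^{\alpha k})$. Hence the parameters for which $e(\cdot,\sigma)$ has a
zero have measure $O(\delta^{\alpha k-m-d})$ for every $\delta$, and so they
form a null set. Thus [G3] holds for almost all small $\sigma$.
\qed

\section{Proof of Theorem~\ref{Thm:2}\label{Se:proof2}}

If $\nu>1$, an interval of values of $\eps$ cannot fill an unstable disc.
Instead we perturb the system at random on a very small scale, so that
different values of $\eps$ act as separate trials. Random perturbations on a
small scale are used in a similar spirit in \cite{MY}.

Condition [G2] is open and dense in the separable space ${\cal S}^r$. So it is
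enough to find a residual subset in a small neighbourhood $\cal U$ of a system
which satisfies [G2]. We may assume that the constants in (\ref{Eq:hyp}), the
$C^1$ bounds and the time $L_0$ are uniform in $\cal U$. We may also assume
that $|B|\le K$ and $\max_{i,j}|v_i(z)-v_j(z)|\ge3c_0>0$ for all $z$ and all
systems in $\cal U$. Let $T$ be so small that each $v_i$ varies by less than
$c_0/4$ on balls of radius $KT$. Put $D_T=\{z\in D:\dist(z,\partial D)>KT\}$.

Given $\theta\in(0,T/2)$, we call a point of $M\times D_T$ {\em $k$-good\/} if
for each $i=0,1,2$ there is a positive $\eps'<1/k$ such that
\begin{equation}\label{Eq:good}
|Z_{\eps'}(T/2+\theta)-Z_{\eps'}(T/2)-\theta v_i(z_0)|<c_0\theta .
\end{equation}
If a point is $k$-good for all $k$, then $Z_\eps$ has no limit on $[0,T]$. So
the theorem follows from the next lemma, applied to all $k$ and to a sequence
of values of $T$ which tends to zero.

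\begin{Lemma}
There is $\theta$ such that, for every $k$, the systems for which the points
that are not $k$-good have measure less than $1/k$ form an open and dense
subset of $\cal U$.
\end{Lemma}

\noindent{\em Proof.}
Inequality (\ref{Eq:good}) is an open condition on the pair formed by the point
and the system. This implies openness. To prove density we start with a smooth
system in $\cal U$ which satisfies [G1]. For a small $\eps$ put
\[
\rho=e^{-\kappa/\eps},\qquad\kappa=\frac{T}{8(r+2)L_0}.
\]
Take a maximal $\rho/2$-separated set in $P$. We call the ball of radius
$2\rho$ around its point $q$ a {\em cell}. Let $\chi_q\ge0$ be supported in
the cell, be equal to $1$ on the concentric ball of radius $\rho$, and have
derivatives of order $j$ of size $O(\rho^{-j})$. Let $\sigma_q$ be independent
random vectors, uniformly distributed in the unit ball of $\R^m$. We regard
$\sigma_q$ as a constant vector field in normal coordinates on $M$ centred at
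the projection of $q$, and replace $b$ by
\[
b^\sigma=b+\rho^{r+1}\sum_q\chi_q\sigma_q .
\]
The cells have bounded overlap, so $\|b^\sigma-b\|_{C^r}=O(\rho)$. In particular
the averages $v_i$ change by $o(1)$ as $\eps\to0$.

Fix $i$ and a point $(y_0,z_0)\in M\times D_T$ with a non-periodic frozen orbit.
Almost every point has such an orbit. We will show that, with probability
tending to $1$ as $\eps\to0$, inequality (\ref{Eq:good}) holds for some
$\eps'\in[\eps,2\eps]$. By Fubini's theorem and dominated convergence, the
expected measure of the points that are not $k$-good then tends to zero, which
proves density.

\medskip\noindent{\em Test cells.}
By [G1] there is $t_1>0$ such that $S=\int_0^{t_1}B(\varphi^ty_0,z_0)\,dt\ne0$.
Consider the position of the unperturbed system at time $t_1$ as a function of
$\eps'\in[\eps,2\eps]$. Its derivative is bounded and has slow component
$S+o(1)$. So we can choose at least $c\eps/\rho$ {\em test values\/} $\eps'$
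whose positions are at least $10\rho$ apart. To each of them we assign a
{\em test cell}, whose centre is $\rho/2$-close to the position. The
perturbation changes this position by $O(\rho^{r+1})$ only.

Any perturbed trajectory with parameter in $[\eps,2\eps]$ meets $O(1/\eps)$ test
cells during the time $T/\eps$. Indeed, all test cells lie in a ball of radius
$O(\eps)$, and the trajectory passes through this ball $O(1/\eps)$ times.
Suppose that in one passage it meets the cells of $\eps'$ and $\eps''$. The
time between the two meetings is $O(|\eps'-\eps''|+\rho)$, while $z$ changes by
at least $c|\eps'-\eps''|-C\rho$. Since $\dot z=O(\eps)$, we get
$|\eps'-\eps''|=O(\rho)$. So each passage meets a bounded number of test cells.

\medskip\noindent{\em A single trial.}
Fix a test value $\eps'$ and all the random vectors except the vector $\sigma$
of its test cell. We claim that (\ref{Eq:good}) holds with conditional
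probability at least $\rho^{1/2}$.

Foliate the unit ball by flat discs parallel to $E^u(\varphi^{t_1}y_0,z_0)$. Let
$\Sigma$ be a leaf which meets the ball of radius $1/2$. Such leaves fill a
fixed proportion of the unit ball. For $\sigma\in\Sigma$ let $X_j(\sigma)$ be
the position at time $jL_0$, and put $Y_j=\rho^{-r-2}DX_j$. In a time interval
of length $L_0$ the trajectory spends a time $O(\rho)$ in the test cell.
Therefore
\begin{equation}\label{Eq:Y}
Y_{j+1}=D\Phi_\sigma^{L_0}(X_j)\,Y_j+O(1),
\end{equation}
where $\Phi_\sigma$ is the perturbed flow and the slow component of the error is
$O(\eps)$.

Fix a large $j_0$. Since $y_0$ is not periodic, for small $\eps$ the test cell
is crossed exactly once before the time $j_0L_0$. Hence
\[
Y_{j_0}=\Bigl(\frac1\rho\int_0^{j_0L_0}\chi_q\,dt\Bigr)
D\varphi^{j_0L_0-t_1}|_{E^u}+o(1),
\]
with slow component $O(\eps)$. The scalar factor lies between two positive
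constants independent of $j_0$. So for large $j_0$ the map $Y_{j_0}$ expands so
strongly that the error in (\ref{Eq:Y}) is absorbed by the margins in
Lemma~\ref{Le:cone}. By induction, for all $j\ge j_0$ the image of $Y_j$ lies in
the cone and $|Y_{j+1}w|\ge2|Y_jw|$ for every $w$.

Let $n=\lfloor T/(2\eps'L_0)\rfloor$. The choice of $\kappa$ gives
$2^n\rho^{r+2}\to\infty$. So in the immersed manifold $X_n(\Sigma)$ the image of
the concentric disc $\frac12\Sigma$ is far from the boundary. Take a maximal
family of disjoint unstable discs with centres in this image. The intrinsic
balls of radius $2\ell$ with the same centres cover the image.

The map $X_n$ has bounded distortion over each of these balls. Indeed, if
$\sigma$ and $\sigma'$ are mapped to the same ball, then
$\dist(X_j(\sigma),X_j(\sigma'))\le C2^{j-n}$. Let $d_j$ be the distance between
the images of $Y_j(\sigma)$ and $Y_j(\sigma')$. Lemma~\ref{Le:cone}, equation
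(\ref{Eq:Y}) and the uniform $C^2$ bound on $b^\sigma$ give
\[
d_{j+1}\le\tfrac12d_j+Cs_j,\qquad s_j=2^{\beta(j-n)}+2^{-j}+\rho .
\]
The logarithms of the two volume expansion factors at step $j$ differ by at
most $C(d_j+s_j)$. Since $n\rho\to0$, the sum of these differences over
$j_0\le j<n$ is bounded. Balls of radii $\ell$ and $2\ell$ are Lipschitz graphs
and have comparable volumes. We conclude that the preimages of our unstable
discs fill a proportion of $\Sigma$ which is bounded away from zero.

Starting from each of these discs, we apply Lemma~\ref{Le:steer}
$\lceil\theta/(\eps'L)\rceil$ times in succession, with $\eta=c_0/4$ and
$v=v_i(z)$. For small $\eps$ all the selected trajectories satisfy
(\ref{Eq:good}). They end on an unstable disc, whose volume is bounded from
below. During a time $t$ the flow expands $\nu$-dimensional volumes at most
$e^{C_1t}$ times, where $C_1$ depends only on $\cal U$. So the selected
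trajectories occupy a proportion at least $ce^{-C_1\theta/\eps}$ of the initial
disc. We set
\[
\theta=\min\{T/4,\ \kappa/(4C_1)\},
\]
which depends only on $T$, $r$ and $\cal U$. Then the conditional probability
is at least $c\rho^{1/4}\ge\rho^{1/2}$, as claimed.

\medskip\noindent{\em Repeated trials.}
We reveal the random vectors gradually. At each step we choose a test value
whose vector has not yet been revealed. We follow its trajectory up to the time
$T/\eps'$ and reveal the vector of each cell when the trajectory meets that
cell. The revealed vectors determine the outcome of the trial. Conditionally on
the history, the remaining vectors are still independent and uniform. So each
trial succeeds with conditional probability at least $\rho^{1/2}$.

A trial reveals $O(1/\eps)$ test cells, so at least $c\eps^2/\rho$ trials can be
made. The probability that all of them fail does not exceed
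$\exp(-c\eps^2\rho^{-1/2})$, which tends to zero.
\qed

\section{Proof of Theorem~\ref{Thm:3}\label{Se:proof3}}

We extend $g_\tau$ to a smooth family of negatively curved metrics which is
defined for all $\tau$ and is constant for large $|\tau|$. The equation of
motion is
\begin{equation}\label{Eq:geod}
\nabla^\tau_t\dot q=-\eps\,g_\tau^{-1}(\partial_\tau g_\tau)\dot q,
\qquad\tau=\eps t ,
\end{equation}
where $\nabla^\tau$ is the Levi-Civita connection of $g_\tau$. Let $M$ be the
bundle of tangent rays, let $y\in M$ be the ray of $\dot q$, and let
$z=(\tau,\log E)$. We obtain a system of the form (\ref{Eq:full}) in which $b$
depends smoothly on $\eps$. Identifying $y$ with the $g_\tau$-unit vector of the
ray, we have
\[
B=\bigl(1,-\partial_\tau g_\tau(y,y)\bigr).
\]
This function is bounded, so we can take for $D$ a large ball. The frozen flows
are geodesic flows at constant speed, and [A1] and [A2] hold. The first
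variation formula for the length shows that
$R(z)=\{1\}\times[R_-(\tau),R_+(\tau)]$.

Guillemin and Kazhdan \cite{GK} proved that on a closed oriented surface of
negative curvature a symmetric 2-tensor with zero integrals over all closed
geodesics is a Lie derivative of the metric. If $R_-(0)=R_+(0)$, this applies to
$h+R_+(0)g_0$, contrary to our assumption. So $R_-(0)<R_+(0)$. The functions
$R_\pm$ are continuous, and the interval in the theorem has positive length.
By Lemma~\ref{Le:follow} and the Arzel\`a--Ascoli theorem, it remains to show
that almost every initial vector is sensitive.

From now on all geometric objects refer to $g_0$. Let $K$ be the curvature, $X$
the generator of the geodesic flow $\varphi^t$, and $y^\perp$ the rotation of
$y$ by $\pi/2$. Let $\Theta=\partial_\tau\nabla^\tau|_{\tau=0}$, which is a
tensor. Differentiating (\ref{Eq:geod}) at $\eps=0$, we find that the normal
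component $n(t)$ of $\partial_\eps q$ satisfies
\[
\ddot n+Kn=t\,F_1(\varphi^ty)+F_0(\varphi^ty),\qquad n(0)=\dot n(0)=0,
\]
where
\[
F_1(y)=-g_0(\Theta(y,y),y^\perp),\qquad F_0(y)=-h(y,y^\perp).
\]
Let $J_y(t)$ be the stable solution of $\ddot J+KJ=0$ with $J_y(0)=1$. It is
positive and decays exponentially together with its derivative, and
$\dot J_y(0)<0$. If $y$ is not sensitive, then $n$ grows at most polynomially,
and by the equation so does $\dot n$. Integrating the derivative of
$J_y\dot n-\dot J_yn$, we see that $y$ is a zero of the continuous function
\[
\Psi(y)=\int_0^\infty J_y(t)\bigl(t\,F_1(\varphi^ty)+F_0(\varphi^ty)\bigr)\,dt .
\]

Suppose that the zeros of $\Psi$ have positive measure. The function
\[
A_y(s)=J_y(s)\Psi(\varphi^sy)=\int_s^\infty
J_y(t)\bigl((t-s)F_1(\varphi^ty)+F_0(\varphi^ty)\bigr)\,dt
\]
is real analytic in $s$. So on each orbit $\Psi$ either vanishes identically or
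has isolated zeros. Hence the zero set is invariant up to a null set. By
ergodicity and continuity, $\Psi\equiv0$. The equality $A_y''(0)=0$ now reads
\[
F_1(y)-XF_0(y)=\dot J_y(0)\,F_0(y)\qquad\mbox{for all }y .
\]
Under $y\mapsto-y$ the function $F_0$ is even, while $F_1$ and $XF_0$ are odd.
Adding the equalities for $y$ and $-y$, we obtain
\[
\bigl(\dot J_y(0)+\dot J_{-y}(0)\bigr)F_0(y)=0 .
\]
The first factor is negative. So $F_0\equiv0$, and then $F_1\equiv0$. The first
identity means that $h=2\psi g_0$ for some function $\psi$. In this case
$F_1(y)=d\psi(y^\perp)$, so $\psi$ is constant. This contradicts the assumption
on $h$.
\qed

\section{Final remarks}

The values of $\eps$ which realise a given path have to depend on the initial
condition. Indeed, the exponential estimate of \cite{Kifer04,Kifer09} and the
Borel--Cantelli lemma give almost everywhere convergence along any fixed
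sequence $\eps_n$ with $\eps_n\log n\to0$.

For $\dim E^u>1$ we have proved less than in Theorem~\ref{Thm:1}. The limit
points are not identified, and the deviation obtained in
Section~\ref{Se:proof2} tends to zero as $r\to\infty$. We do not know whether
divergence holds on an open and dense set of smooth systems in this case. The
setting of \cite{Kifer09} also includes hyperbolic attractors which are proper
subsets of $M$, and these have not been considered here.

\end{document}
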